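\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}[section]

\newcommand{\cC}{\mathcal C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}

\begin{document}

\title[Effective determination of large torsion]{On the effective determination of large torsion subgroups of elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\mid N$ and let $\ell$ be a prime not dividing $N$. We prove that the points of degree at most $d$ on $X_1(M,N)$ can be determined effectively as soon as $MN\gg \ell d$. It follows that the largest odd order of a group of torsion points on an elliptic curve over a number field of degree at most $d$ is a computable function of $d$. The results are unconditional.
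\end{abstract}

\maketitle

Write $\cC_n$ for the cyclic group of order $n$. The torsion subgroup of an elliptic curve $E$ over a number field $K$ has the form $\cC_M\times\cC_N$ with $M\mid N$, and one would like to know which of these groups occur when $[K:\Q]$ is prescribed. We use the following notation.
\begin{itemize}
\item $\Phi(d)$ is the set of groups $E(K)_{\tors}$, up to isomorphism, with $[K:\Q]=d$.
\item $B(d)$ is the largest order of $E(K)_{\tors}$ with $[K:\Q]\le d$.
\item For a prime $\ell$, $B_\ell(d)$ is the largest order of the prime-to-$\ell$ part of $E(K)_{\tors}$ with $[K:\Q]\le d$.
\end{itemize}

The set $\Phi(d)$ has been found for $d=1$ by Mazur \cite{Maz}, for $d=2$ by Kenku, Momose and Kamienny \cite{KeM,Kam}, for $d=3,4$ in \cite{DEHMZ,DN}, and for $d=5,6$ by Najman \cite{N5,N6}. The hard part of the problem is to control finitely many exceptional curves. For instance, Gonz\'alez-Jim\'enez and Lozano-Robledo \cite{GJLR} described how the torsion of elliptic curves over $\Q$ grows in quartic fields, outside an undetermined finite set of $j$-invariants. In general, $X_1(M,N)$ has finitely many points of degree at most $d$ once $MN^2$ is large compared with $d$ \cite{Fre,Abr}. This rests on a theorem of Faltings, and gives no way of finding the points.

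Much more is known about upper bounds. Merel \cite{Mer} proved that $B(d)$ is finite (see also \cite{Yap}), and Parent \cite{Par} gave an explicit bound for prime powers, exponential in $d$. Hindry and Silverman \cite{HS} obtained $\#E(K)_{\tors}\ll d\log 2d$ when $j(E)$ is integral. The true order of $B(d)$ is expected to be $d\log\log d$, which is attained by curves with complex multiplication \cite{Bre,CP}. Derickx and Stoll \cite{DSt} obtain a linear bound for torsion primes from conjectures on analytic ranks. Alp\"oge has announced results that would bound torsion primes polynomially (see \cite[\S1.4]{Tur}); we do not use them. An upper bound, however, does not tell us which of the groups below it occur.

Our first result answers that question, in every degree, for all groups whose order exceeds a suitable multiple of $d$. Put
$$\kappa(\ell)=\min\{50\ell^3,\ c\,\ell\},$$
where $c\ge200$ is an effectively computable absolute constant fixed in the proof. Thus $\kappa(2)=400$. Degrees of points are always taken over $\Q$.

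\begin{theorem}\label{main1}
There is an algorithm which, given $d\ge1$, integers $M\mid N$ and a prime $\ell\nmid N$ such that $MN>\kappa(\ell)\,d$, lists all the points of degree at most $d$ on $X_1(M,N)$.
\end{theorem}

We deduce this from a geometric statement. Regard $X=X_1(M,N)$ as a curve over $\Q$ with $\varphi(M)$ geometric components, and let $J=\operatorname{Pic}^0(X)$. If $\varphi(M)\mid d$, let $X^{(d)}$ be the variety of effective divisors of degree $d/\varphi(M)$ on each component. Let $J^e$ be the part of $J$ attached to the newforms $f$ with $L(f,1)\ne0$. It has rank zero over $\Q$.

\begin{theorem}\label{main2}
If $\ell\nmid N$, $\varphi(M)\mid d$ and $MN>\kappa(\ell)\,d$, then the Abel--Jacobi morphism $X^{(d)}\to J^e$ is finite.
\end{theorem}

The linear range is best possible up to the constant: the theorem fails for $X_1(p)$ and $d=p-1$ (Example \ref{ex-plus}). It is important that not even a logarithm is lost for fixed $\ell$. Indeed $B_\ell(d)/d\to\infty$ (Example \ref{ex-cm}), although it is expected to do so only like $\log\log d$. So for large $d$ the extremal curves, whatever they are, fall within the range of Theorem \ref{main1}.

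\begin{corollary}\label{cor}
\begin{enumerate}
\item For every prime $\ell$, the function $d\mapsto B_\ell(d)$ is computable.
\item There are an absolute constant $c'$ and an algorithm which, given $d$, lists every $G\in\Phi(d)$ such that either $|G|>c'd\log 2d$ or the odd part of $|G|$ exceeds $400d$.
\end{enumerate}
\end{corollary}

Rank zero quotients have been the main tool in this subject since \cite{Maz,Kam,Mer}, where the Abel--Jacobi map is studied near the cusps. Its global behaviour is used in \cite{DEHMZ} for particular levels, and by Parent \cite{Par2} to bound the heights of quadratic points on $X_0(p)$. Our proof of Theorem \ref{main2} has two steps. First, we turn the vanishing of $L(f,1)$ into an exact relation among Hecke operators, with non-negative coefficients and total degree about $MN$. Second, we apply this relation to a contracted curve in characteristic $\ell$, and intersect the result with a Frobenius twist of one of its branches. The supersingular points then give more intersections than the degrees allow. The use of supersingular points is borrowed from the gonality bounds of Ogg \cite{Ogg} and of \cite{BGGP}.

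\begin{remark}
These results fall short of the main conjecture in two ways. They give no new upper bound for $B(d)$. They also do not show that $B(d)$ itself is computable, because of the factor $\ell$ lost when $N$ is divisible by all small primes. In Corollary \ref{cor}(1), the algorithm is explicit for $d$ beyond an explicit, very large threshold; the finitely many earlier values enter as a table which we cannot write down.
\end{remark}

\section{Auxiliary results}

Let $M\mid N$ with $N\ge5$. The curve $X$ is smooth and projective over $\Z[1/N]$. It compactifies the fine moduli space of pairs $(E,\iota)$, where $\iota$ embeds $\cC_M\times\cC_N$ in $E$ \cite{KM}. Its geometric components are indexed by the Weil pairing $\zeta$ of the basis of $E[M]$ given by $\iota$. On each component $j$ has degree
\begin{equation}\label{mu}
\mu=\frac{MN^2}{2}\prod_{p\mid N}(1-p^{-2})\ \ge\ \frac{3}{\pi^2}MN^2,
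\end{equation}
and the genus $g$ satisfies $2g-2\le\mu/6$.

For $(n,M)=1$ and $(a,N)=1$ put
$$T_n(E,\iota)=\sum_H(E/H,\iota),\qquad \langle a\rangle(E,\iota)=(E,a\iota),$$
where $H$ runs over the subgroups of order $n$ that meet the image of $\iota$ trivially. Then $\deg T_n\le\sigma(n)$. These correspondences generate a commutative ring $\T$ of endomorphisms of the abelian scheme $J$, and
\begin{equation}\label{euler}
\sum_{(n,M)=1}T_n n^{-s}=\prod_{p\nmid M}\bigl(1-T_pp^{-s}+\langle p\rangle p^{1-2s}\bigr)^{-1},
\end{equation}
where $\langle p\rangle=0$ if $p\mid N$. In characteristic $p\nmid N$ we have the Eichler--Shimura relation
\begin{equation}\label{ES}
T_p=F+p\langle p\rangle F^{-1},\qquad F(E,\iota)=(E^{(p)},\iota^{(p)}).
\end{equation}

If we remember the subgroup $\iota(\cC_M)$ but not its generator, each complex component of $X$ is identified with the modular curve $X'$ of
$$\Gamma=\Gamma_0(MN)\cap\Gamma_1(N)$$
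(compare \cite{DSu}). The point $\tau$ corresponds to $(\CC/\langle1,M\tau\rangle,\langle\tau\rangle,1/N)$. Under these identifications, $T_n$ maps the component $\zeta$ to the component $\zeta^n$ by the classical operator $T'_n$ of $X'$.

Let $\T^0\subseteq\T$ be generated by the $T_p$ and $\langle p\rangle$ with $p\nmid N$. By the last paragraph, $\T^0$ acts semisimply on $\operatorname{Lie}J\otimes\CC$. Each of its systems of eigenvalues belongs to a weight two newform $f$, namely the twist of an eigenform on $\Gamma$ by a character modulo $M$. Hence $\T^0\otimes\Q$ is a product of number fields, one for each Galois orbit of such $f$. The condition $L(f,1)\ne0$ depends only on the orbit \cite{Shi}. Let $e\in\T^0\otimes\Q$ be the idempotent that is $1$ exactly on the orbits with $L(f,1)\neq0$. We set $J^e=tJ$, where $t\in\T^0$ is any positive integer multiple of $e$.

\begin{theorem}[Kato, {\cite[Cor.~14.3]{Kat}}]\label{kato}
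If $A/\Q$ is a quotient of some $J_1(n)$ and $L(A,1)\ne0$, then $A(\Q)$ is finite.
\end{theorem}

\begin{proposition}\label{rank0}
The group $J^e(\Q)$ is finite.
\end{proposition}

\begin{proof}
Consider the part of a rational Tate module of $J$ on which $\T^0$ acts through $f$. By \eqref{ES}, almost every Frobenius element satisfies there the characteristic polynomial that it has in the two-dimensional representation of $f$. That representation is absolutely irreducible, so this part is a sum of copies of it \cite{BLR}. By Faltings' isogeny theorem, the corresponding factor of $J$ is isogenous to a power of the modular abelian variety $A_f$. Now apply Theorem \ref{kato}.
\end{proof}

We next construct the relation among Hecke operators. Write $\sinc x=(\sin x)/x$.

\begin{lemma}\label{band}
Let $f(z)=\sum_{n\ge1}a_ne^{2\pi inz}$ with $a_n=O(n)$, and let $Q>0$. Suppose that
$$f(iy)=O\bigl(y^{-2}e^{-2\pi/(Qy)}\bigr)\quad(y\to0),\qquad \int_0^\infty f(iy)\,dy=0 .$$
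Then $\sum_{n\ge1}\frac{a_n}{n}\sinc^4(\beta\sqrt n)=0$ whenever $0<\beta<\pi/\sqrt Q$.
\end{lemma}

\begin{proof}
Put $\Theta(u)=\sum a_nn^{-1}e^{-nu}$. It decays exponentially as $u\to\infty$. By the hypotheses, as $u\to0$,
$$\Theta(u)=\int_u^\infty f\Bigl(\frac{iv}{2\pi}\Bigr)dv=-\int_0^u f\Bigl(\frac{iv}{2\pi}\Bigr)dv=O\bigl(e^{-4\pi^2/(Qu)}\bigr).$$
The function $\Psi(s)=\sum a_nn^{-1}e^{-s\sqrt n}$ is holomorphic for $\operatorname{Re}s>0$. For real $s>0$ we have $e^{-s\sqrt n}=\frac{s}{2\sqrt\pi}\int_0^\infty e^{-nu-s^2/(4u)}u^{-3/2}du$, and so
$$\Psi(s)=\frac{s}{2\sqrt\pi}\int_0^\infty\Theta(u)\,e^{-s^2/(4u)}u^{-3/2}\,du .$$
The right side is holomorphic and \emph{odd} on the disc $|s|<4\pi/\sqrt Q$, and it continues $\Psi$ to that disc.

Let $\psi$ be the fourfold convolution of the uniform probability measure on $[-\beta,\beta]$. It is even, it is supported on $[-4\beta,4\beta]$, and its Fourier transform is $\sinc^4(\beta x)$. For $\eta>0$,
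$$\int\Psi(\eta+iv)\,d\psi(v)=\sum_{n\ge1}\frac{a_n}{n}e^{-\eta\sqrt n}\sinc^4(\beta\sqrt n).$$
Let $\eta\to0$. The left side tends to $0$ because $\Psi$ is odd and $4\beta<4\pi/\sqrt Q$. The terms on the right are $O(n^{-2})$, so we may pass to the limit term by term.
\end{proof}

\begin{proposition}\label{relation}
Let $\nu$ be either $1$ or a prime not dividing $N$. Put $Q=\nu^2MN$, and let $0<\beta<\pi/\sqrt Q$. Then, in $\T\otimes\R$,
$$(1-e)\sum_{(n,\nu M)=1}\frac{\sinc^4(\beta\sqrt n)}{n}\,T_n=0 .$$
\end{proposition}

\begin{proof}
Let $\lambda$ be a linear form on $\T\otimes\R$. Put $a_n=\lambda((1-e)T_n)$ if $(n,\nu M)=1$, and $a_n=0$ otherwise. We check that $f=\sum a_ne^{2\pi inz}$ satisfies the hypotheses of Lemma \ref{band}.

On $J_\CC=\Jac(X')^{\varphi(M)}$, the operator $T_n$ is $T'_n$ followed by a permutation of the factors that depends only on $u=n\bmod M$. Hence $\lambda((1-e)T_n)=\lambda_u(T'_n)$ for certain linear forms $\lambda_u$ on the Hecke algebra of $X'$. By the duality between this algebra and cusp forms \cite[\S12.4]{DI}, the series $f_u=\sum_{n\ge1}\lambda_u(T'_n)e^{2\pi inz}$ lies in $S_2(\Gamma)$. So $a_n=O(n)$. Detecting the class of $n$ modulo $\nu M$ by additive characters, we see that $f$ is a linear combination of functions $f_u(z+a/b)$ with $b\mid\nu M$ and $(a,b)=1$.

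Take $\gamma\in\mathrm{SL}_2(\Z)$ with first column $(a,b)$, and let $w=Q/b^2$. Then $w\in\Z$, $N\mid wb$ and $MN\mid wb^2$. Therefore
$$\gamma\begin{pmatrix}1&w\\0&1\end{pmatrix}\gamma^{-1}=\begin{pmatrix}1-wab&wa^2\\-wb^2&1+wab\end{pmatrix}\in\Gamma,$$
and the cusp form $f_u|\gamma$ has period $w$. The point $\gamma^{-1}(a/b+iy)$ has imaginary part $1/(b^2y)$. It follows that $f_u(a/b+iy)=O(y^{-2}e^{-2\pi/(Qy)})$, which is the first hypothesis.

The second hypothesis says that the entire function $\sum a_nn^{-s}$ vanishes at $s=1$. The algebra $\T\otimes\CC$ acts faithfully on $\operatorname{Lie}J\otimes\CC$. The image of $1-e$ is the sum of the $\T^0$-eigenspaces of newforms $f_0$ with $L(f_0,1)=0$. By \eqref{euler}, on such an eigenspace $\sum_{(n,\nu M)=1}T_nn^{-s}$ is the product of $L(f_0,s)$, a Dirichlet polynomial, and the operators $(1-T_pp^{-s})^{-1}$ with $p\mid N$, $p\nmid M$. For these $p$ the eigenvalues of $T_p$ have absolute value at most $\sqrt p$. So the last factors are holomorphic at $s=1$, and the product vanishes there.
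\end{proof}

The total degree of the relation is bounded as follows.

\begin{lemma}\label{mass}
Let $Q\ge18$ and $W(x)=\min\{1,(Q/9x)^2\}$. Then
$$\sum_{(n,M)=1}\frac{\sigma(n)}{n}W(n)\le\varphi(M)\Bigl(0.37\,\frac QM+\log Q\Bigr).$$
\end{lemma}

\begin{proof}
Since $\sigma(n)/n=\sum_{b\mid n}1/b$, the sum is at most $\sum_{b\ge1}b^{-1}\sum_{(m,M)=1}W(bm)$. The function $W$ is non-increasing and has integral $2Q/9$. So each class of $m$ modulo $M$ contributes at most $W(b)+2Q/(9bM)$ to the inner sum. Finally, $2\zeta(2)/9<0.37$ and $\sum_bW(b)/b\le\log(Q/9)+2\le\log Q$.
\end{proof}

We now pass to characteristic $\ell\nmid N$. Let $k=\overline{\F}_\ell$, let $C/k$ be a smooth projective connected curve, and let $\Omega$ be an algebraic closure of $k(C)$. A point $x\in X(\Omega)$ is given by a morphism $x:C'\to X_k$ from a finite, possibly inseparable, cover $C'$ of $C$. It induces homomorphisms $x_*:\Jac(C')\to J_k$ and $x^*:J_k\to\Jac(C')$. For points $x,y$ defined on the same $C'$, put
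$$h(x)=\frac{\deg x}{[C':C]},\qquad x\cdot y=\frac{\deg\,(x,y)^*\mathcal O(\Delta)}{[C':C]},\qquad \langle x,y\rangle=\frac{\tr(x_*y^*)}{[C':C]}.$$
Here $\deg x$ is the degree onto the component containing $x$, $\Delta$ is the diagonal, and the trace is taken on a Tate module of $J_k$ at a prime other than $\ell$. These numbers do not depend on $C'$, and we extend them linearly to divisors.

\begin{lemma}\label{geom}
Let $x,y\in X(\Omega)$ be non-constant, and put $\phi=\langle\ell\rangle^{-1}F^2$.
\begin{enumerate}
\item If $x$ and $y$ lie on the same component, then $\langle x,y\rangle=h(x)+h(y)-x\cdot y$. Otherwise $\langle x,y\rangle=x\cdot y=0$.
\item $x\cdot y\ge0$ if $x\ne y$, and $x\cdot x\ge-\mu\,h(x)/6$.
\item $h(Fx)=\ell\,h(x)$. If $\ell\nmid n$, every point $z$ of $T_nx$ has $h(z)=h(x)$.
\item $\phi x$ lies on the component of $x$, and $x\cdot\phi x\ge\frac{\ell-1}{12}\,\mu\,h(x)$.
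\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is Weil's trace formula for the coincidences of two maps of curves.

(2) If $x\neq y$, then $(x,y)^*\Delta$ is an effective divisor. Also $x\cdot x=(2-2g)h(x)$.

(3) The morphism $F$ has degree $\ell$. The degree of $j\circ x$ is twelve times the degree of the Hodge bundle of the N\'eron model of the corresponding elliptic curve, once this curve is semistable. An isogeny of degree prime to $\ell$ induces an isomorphism of Hodge bundles.

(4) The maps $F^2$ and $\langle\ell\rangle$ both raise the Weil pairing to the power $\ell^2$, so $\phi$ preserves each component. If $E/k$ is supersingular, then $[\ell]$ is purely inseparable of degree $\ell^2$. It therefore differs from the Frobenius isogeny $E\to E^{(\ell^2)}$ by an isomorphism, and $F^2(E,\iota)\simeq(E,\ell\iota)$. Thus $\phi$ fixes every supersingular point.

A curve $E$ has $2\mu$ level structures with a given Weil pairing, and $\operatorname{Aut}E$ permutes them freely. By the Eichler--Deuring formula $\sum1/\#\operatorname{Aut}E=(\ell-1)/24$ \cite[Cor.~12.4.6]{KM}, each component has $(\ell-1)\mu/12$ supersingular points. The divisor $(x,\phi x)^*\Delta$ is the pullback by $x$ of the divisor of fixed points of $\phi$, which gives the bound.
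\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

The hypothesis of both theorems gives $MN>400$, so $N\ge21$. Suppose that $d=\varphi(M)d_0$. The scheme $X^{(d)}$ is projective over $\Z[1/N]$, and we define
$$\alpha:X^{(d)}\to J,\qquad \alpha(D)=[\mu D-d_0\,j^*(\infty)].$$
The morphism in Theorem \ref{main2} is $t\alpha$, where $t\in\T^0$ is a positive multiple of $e$.

\begin{proof}[Proof of Theorem \ref{main2}]
The locus where $t\alpha$ is not quasi-finite is closed in $X^{(d)}$, hence proper over $\Z[1/N]$. So it is enough to show that $t\alpha$ contracts no curve in characteristic $\ell$.

Suppose that it does. After passing to a cover of that curve, we obtain a curve $C/k$ and maps $x_1,\dots,x_d:C\to X_k$, with $d_0$ of them on each component and not all of them constant, such that $t\circ\sum_i(x_i)_*=0$. Discard the constant maps, for which $(x_i)_*=0$. Let $D$ be the sum of the others, and put $h=\max_i h(x_i)>0$.

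Let $\nu\in\{1,\ell\}$ and $Q=\nu^2MN$. Let $V(n)$ be one of the functions $\sinc^4(\beta\sqrt n)$ with $0<\beta\le 3/\sqrt Q$, or an average of them over a closed interval of such $\beta$. We choose $\nu$ and $V$ below. All sums over $n$ are restricted to $(n,\nu M)=1$. When $\ell\mid n$, we use the formula
\begin{equation}\label{Tl}
T_{\ell^rm}=\sum_{a+b=r}\ell^{b}\langle\ell\rangle^{b}F^{a-b}\,T_m\qquad(\ell\nmid m),
\end{equation}
which follows from \eqref{euler} and \eqref{ES}, to view $T_nD$ as an effective divisor over $\Omega$. By Lemma \ref{geom}(3) and \eqref{Tl}, we have $h(T_nx_i)=\deg(T_n)h(x_i)$ for every $n$. Write
$$\sum_n\frac{V(n)}{n}\,T_nD=\sum_{z\in X(\Omega)}w(z)\,z .$$
The weights $w(z)$ are non-negative and have finite sum. Among the points with $h(x)=h$, choose $x$ with $w(x)$ maximal. Then $w(x)\ge V(1)$. Put $y=\phi x$, so that $h(y)=\ell^2h$.

Since $e$ kills $\sum_i(x_i)_*$, Proposition \ref{relation} gives
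$$\sum_n\frac{V(n)}{n}\langle T_nD,y\rangle=0 .$$
For each $n$, there are at most $d_0$ indices $i$ for which $T_nx_i$ lies on the component of $y$. So by Lemma \ref{geom}(1),
$$\sum_n\frac{V(n)}{n}\;T_nD\cdot y\ \le\ (\ell^2+1)\,h\,d_0\sum_n\frac{\sigma(n)}{n}V(n).$$
On the left we keep only the contributions of $x$ and $y$. By Lemma \ref{geom}(2) and (4), after dividing by $h$,
\begin{equation}\label{key}
\mu\Bigl(\frac{\ell-1}{12}\,w(x)-\frac{\ell^2}{6}\,w(y)\Bigr)\ \le\ (\ell^2+1)\,d_0\sum_n\frac{\sigma(n)}{n}V(n).
\end{equation}
We use this inequality twice.

\smallskip
\emph{(i) The bound $MN\le50\ell^3d$.} Take $\nu=\ell$ and $V(n)=\sinc^4(3\sqrt{n/Q})$. Then $V\le W$, with $W$ as in Lemma \ref{mass}. Also $V(1)\ge0.99$, since $Q>1600$. Only $n$ prime to $\ell$ occur, so every $z$ with $w(z)>0$ has $h(z)\le h$. Hence $w(y)=0$. Moreover $\log Q\le2\log(\ell N)\le0.09\,\ell^2N$. Now \eqref{mu}, \eqref{key} and Lemma \ref{mass} give
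$$0.99\cdot\frac{\ell-1}{4\pi^2}\,MN^2\le0.46\,(\ell^2+1)\,\ell^2N\,d .$$
Since $(\ell^2+1)/(\ell-1)\le5\ell/2$, we get $MN\le46\ell^3d$.

\smallskip
\emph{(ii) The bound $MN\le c\,\ell d$.} Take $\nu=1$ and
$$V(n)=2\int_{1/2}^1\sinc^4\bigl(3\theta\sqrt{n/Q}\bigr)\,d\theta .$$
The ratio $V/W$ lies between two positive absolute constants. So there is an absolute constant $c_0$ with $V(\ell^2n)\le c_0V(n)$ for all $n$.

Put $x'=\langle\ell\rangle^{-1}x$, so that $y=F^2x'$ and $h(x')=h$. By \eqref{Tl}, the divisor $\langle\ell\rangle^bF^{a-b}T_mD$ enters the definition of $w$ with weight $V(\ell^{a+b}m)/(\ell^am)$. Its points have height at most $\ell^{a-b}h$, so it can contain $y$ only if $a\ge2$. In that case $x'$ occurs with the same multiplicity in the term indexed by $(a-2,b,m)$. Comparing the two weights and summing, we obtain
$$w(y)\le c_0\,\ell^{-2}w(x')\le c_0\,\ell^{-2}w(x).$$
If $\ell\ge4c_0+1$, the left side of \eqref{key} is therefore at least $\mu(\ell-1)V(1)/24\gg\ell MN^2$. By Lemma \ref{mass}, the right side is $\ll\ell^2Nd$. Hence $MN\ll\ell d$. For $\ell<4c_0+1$, the same estimate follows from (i). All the implied constants are absolute and effective, and we fix $c\ge200$ accordingly.

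\smallskip
Together, (i) and (ii) contradict $MN>\kappa(\ell)d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The hypothesis is preserved when $d$ decreases, so it suffices to list the closed points of degree exactly $d$. Such a point can exist only if $\varphi(M)\mid d$. The sum $D$ of its conjugates is then a rational point of $X^{(d)}$.

Modular symbols compute the action of $\T^0$ on the homology of $X$, and they decide for each newform whether $L(f,1)=0$ \cite{Ste}. So we can write a positive multiple $t_0$ of $e$ as an integral polynomial in the correspondences $T_p$ and $\langle p\rangle$. By Proposition \ref{rank0}, the group $t_0J(\Q)$ is finite. It therefore injects into $J(\F_p)$ for any odd prime $p\nmid N$. Hence $t=\#J(\F_p)\,t_0$ kills $J(\Q)$, and $D$ belongs to
$$\Sigma=\bigl\{D\in X^{(d)}(\overline\Q):\ t\bigl(\mu D-d_0\,j^*(\infty)\bigr)\text{ is principal}\bigr\}.$$
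By Theorem \ref{main2}, the set $\Sigma$ is finite.

Equations for a projective model of $X$ and for the correspondences occurring in $t$ can be computed. Two effective divisors $D_1,D_2$ of given degree are linearly equivalent if and only if $D_1+\operatorname{div}P_1=D_2+\operatorname{div}P_2$ for two forms $P_1,P_2$ of the same, effectively bounded, degree that vanish on no component. So $\Sigma$ is defined by an explicit first-order formula over $\overline\Q$. Quantifier elimination then produces the finite list of its elements. We keep the divisors in the list that consist of a single Galois orbit.
\end{proof}

\section{Examples}

The first example shows that the range of our theorems contains non-cuspidal points in every large degree. The second shows that it cannot be much enlarged.

\begin{example}\label{ex-cm}
Let $E$ be the curve $y^2=x^3-x$, which has complex multiplication by $\Z[i]$. For a non-zero ideal $\mathfrak m$, put $\varphi(\mathfrak m)=\#(\Z[i]/\mathfrak m)^\times$. The group $E[\mathfrak m]$ has order $\mathrm N\mathfrak m$, and its points are defined over a field of degree at most $2\varphi(\mathfrak m)$; compare \cite{Bre}.

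Fix a prime $\ell$ and a number $R>0$, and let $\mathfrak p\nmid\ell$ be a prime ideal of norm at most $5$. The product $\prod_{\mathfrak q}(1-1/\mathrm N\mathfrak q)$ over all prime ideals is $0$. So we can find an ideal $\mathfrak m$, divisible by $\mathfrak p$ and prime to $\ell$, with $\mathrm N\mathfrak m>10R\,\varphi(\mathfrak m)$. Given $d\ge2\varphi(\mathfrak m)$, take $r\ge0$ maximal with $2\varphi(\mathfrak m\mathfrak p^r)\le d$. Then $d<10\,\varphi(\mathfrak m\mathfrak p^r)$, and
$$B_\ell(d)\ge\mathrm N(\mathfrak m\mathfrak p^r)>10R\,\varphi(\mathfrak m\mathfrak p^r)>Rd .$$
Taking $R=\kappa(\ell)$, we obtain an explicit $d_\ell$ such that $B_\ell(d)>\kappa(\ell)d$ for all $d\ge d_\ell$.
\end{example}

\begin{example}\label{ex-plus}
Let $p\ge5$ be prime. Theorem \ref{main2} applies to $X_1(p)$ for $d<p/400$. On the other hand, the fibres of $X_1(p)\to X_0^+(p)$ form a curve in $X^{(p-1)}$. Every newform on $X_0^+(p)$ has sign $-1$, so $e$ kills the image of its Jacobian. This curve is therefore contracted in $J^e$. Note also that every rational point of $X_0^+(p)$ lifts to a point of degree at most $p-1$ on $X_1(p)$. So extending Theorem \ref{main1} to $d=p-1$ would give an effective determination of $X_0^+(p)(\Q)$.
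\end{example}

\section{Computations}

It remains to pass from points on modular curves to torsion subgroups. The procedures below always terminate, but we make no claim that they are practical.

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{Par}, a point of prime power order over a field of degree at most $d$ has order at most $129(5^d-1)(3d)^6$. So for each $d$ we have an explicit finite list of candidate pairs $(M,N)$.

(1) Let $d\ge d_\ell$, with $d_\ell$ as in Example \ref{ex-cm}. Then $B_\ell(d)$ is the largest value of $MN$ among the candidates such that $\ell\nmid N$, $MN>\kappa(\ell)d$, and $X_1(M,N)$ has a non-cuspidal point of degree at most $d$. Theorem \ref{main1} decides the last condition. The finitely many values with $d<d_\ell$ do not affect computability.

(2) Let $G=\cC_M\times\cC_N$ be a candidate satisfying one of the two conditions. We first list the points of degree at most $d$ on $X_1(M,N)$.
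\begin{itemize}
\item Suppose that the odd part of $|G|$ exceeds $400d$. Apply Theorem \ref{main1} with $\ell=2$ to the odd part of $G$, and compute the preimages on $X_1(M,N)$ of the points found.
\item Suppose that $|G|>c'd\log2d$. The least prime $\ell\nmid N$ satisfies $\ell\ll\log2|G|$. So $|G|>c\,\ell d$ if $c'$ is large enough, and Theorem \ref{main1} applies directly.
\end{itemize}
Each non-cuspidal point $x$ on the list gives an elliptic curve $E_x$ over its residue field $\Q(x)$, and we can compute $E_x(\Q(x))_{\tors}$. We claim that $G\in\Phi(d)$ if and only if $E_x(\Q(x))_{\tors}\simeq G$ for some $x$ whose degree divides $d$.

If $E(K)_{\tors}\simeq G$ with $[K:\Q]=d$, then $E$ is the base change of some $E_x$ with $\Q(x)\subseteq K$, and this $x$ has the required property. Conversely, let $x$ be such a point. Only finitely many torsion points of $E_x$ have degree at most $d$; let $L$ be the finite Galois extension of $\Q(x)$ that they generate. Choose an extension $K/\Q(x)$ of degree $d/\deg x$ that is totally ramified at a prime unramified in $L$. Then $K\cap L=\Q(x)$, so $E_x(K)_{\tors}\simeq G$.
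\end{proof}

\begin{thebibliography}{99}
\bibitem{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no. 20.
\bibitem{BGGP} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez and B. Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. 127 (2005).
\bibitem{BLR} N. Boston, H. W. Lenstra and K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{Bre} F. Breuer, \emph{Torsion bounds for elliptic curves and Drinfeld modules}, J. Number Theory 130 (2010).
\bibitem{CP} P. L. Clark and P. Pollack, \emph{The truth about torsion in the CM case, II}, Q. J. Math. 68 (2017).
\bibitem{DEHMZ} M. Derickx, A. Etropolski, M. van Hoeij, J. Morrow and D. Zureick-Brown, \emph{Sporadic cubic torsion}, Algebra Number Theory 15 (2021).
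\bibitem{DN} M. Derickx and F. Najman, \emph{Classification of torsion of elliptic curves over quartic fields}, arXiv:2412.16016.
\bibitem{DSt} M. Derickx and M. Stoll, \emph{Prime order torsion on elliptic curves over number fields. Part I: Asymptotics}, preprint (2025).
\bibitem{DSu} M. Derickx and A. V. Sutherland, \emph{Torsion subgroups of elliptic curves over quintic and sextic number fields}, Proc. Amer. Math. Soc. 145 (2017).
\bibitem{DI} F. Diamond and J. Im, \emph{Modular forms and modular curves}, in: Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17 (1995).
\bibitem{Fre} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. 85 (1994).
\bibitem{GJLR} E. Gonz\'alez-Jim\'enez and \'A. Lozano-Robledo, \emph{On the torsion of rational elliptic curves over quartic fields}, Math. Comp. 87 (2018).
\bibitem{HS} M. Hindry and J. H. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris 329 (1999).
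\bibitem{Kam} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992).
\bibitem{Kat} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108 (1985).
\bibitem{KeM} M. A. Kenku and F. Momose, \emph{Torsion points on elliptic curves defined over quadratic fields}, Nagoya Math. J. 109 (1988).
\bibitem{Maz} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{Mer} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).
\bibitem{N5} F. Najman, \emph{Classification of torsion of elliptic curves over quintic fields}, arXiv:2609.12846.
\bibitem{N6} F. Najman, \emph{Classification of torsion of elliptic curves over sextic fields}, arXiv:2611.03933.
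\bibitem{Ogg} A. P. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France 102 (1974).
\bibitem{Par} P. Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. 506 (1999).
\bibitem{Par2} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory 12 (2018).
\bibitem{Shi} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977).
\bibitem{Ste} W. Stein, \emph{Modular forms, a computational approach}, Grad. Studies in Math. 79 (2007).
\bibitem{Tur} G. C. Turca\c s, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.
\bibitem{Yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.
\end{thebibliography}

\end{document}
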